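# Membership problems in Artin groups and surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gray and Nyberg-Brodda classified the Artin groups with decidable submonoid membership problem. They left open the corresponding classifications for the identity problem, the group problem and subgroup membership, and they identified surface groups as an obstacle to treating Coxeter groups. We obtain all three classifications, and one for the freeness problem. We also prove that rational subset membership, and hence submonoid membership, is decidable in every closed hyperbolic surface group and every cocompact reflection group of the hyperbolic plane.

## 1. Introduction

Let G be a finitely generated group. For a finite list X of elements of G, let Sgp(X) be the subsemigroup it generates. Given X:

- the *identity problem* asks whether 1 ∈ Sgp(X);
- the *group problem* asks whether Sgp(X) is a group;
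- the *freeness problem* asks whether Sgp(X) is a free semigroup with basis X.

In the subgroup, submonoid and rational subset *membership problems*, both the subset and the element are part of the input.

Let A(Γ) be the Artin group of a finite simple graph Γ with edge labels at least 2. Write A(P₄) and A(Cₙ) for the right-angled Artin groups of the four-vertex path and the n-cycle. We consider induced subgraphs of four types:

- **(a)** a square with all sides labelled 2, in which each diagonal is absent or has label greater than 2;
- **(b)** a triangle with at most one label equal to 2;
- **(c)** a four-vertex path with all labels 2, or a three-vertex path with at most one label equal to 2;
- **(d)** a chordless cycle of length at least 4, with arbitrary labels.

### Previous results

The following theorem extends work of Lohrey and Steinberg [LS]. The classification for submonoids and rational subsets was also obtained by Foniqi [F].

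**Theorem 0** (Gray and Nyberg-Brodda [GN, Theorems 4.4 and 4.5]). *If Γ has no induced subgraph of type (a), (b) or (c), then A(Γ) has decidable rational subset membership. If Γ has one of type (a), then A(Γ) contains F₂ × F₂. If it has one of type (b) or (c), then A(Γ) contains A(P₄). In the latter cases submonoid membership is undecidable.*

To my knowledge, the best results on the remaining problems are as follows.

- The identity and group problems [BP] and the freeness problem [CHK] are undecidable in F₂ × F₂. They are therefore undecidable in the braid groups Bₙ for n ≥ 5 [KP]. This does not cover A(P₄) or B₄, which do not contain F₂ × F₂.
- Kazachkov [K] recently proved that A(Cₙ), for n ≥ 5, has a finitely generated subgroup with undecidable membership problem. He deduced classifications for subgroup membership in right-angled Artin groups, Artin groups of large type, and mapping class groups.
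- In hyperbolic surface groups, membership has been decided for special families of submonoids [FG, ABDFR]. The general problem is listed as open in [GN] and [FG]. The last question in [GN] concerns the right-angled Coxeter group of the pentagon.

### New results

**Theorem A.** *Each of the identity, group and freeness problems is decidable in A(Γ) if and only if Γ has no induced subgraph of type (a), (b) or (c). In particular, each is decidable in Bₙ if and only if n ≤ 3.*

*In any finitely generated group containing A(P₄), each of the three problems is undecidable even when all but one of the input elements are suitably fixed.*

**Theorem B.** *Subgroup membership is decidable in A(Γ) if and only if Γ has no induced subgraph of type (a), (b) or (d). Otherwise A(Γ) has a fixed finitely generated subgroup with undecidable membership problem.*

By Gordon [Go] and Wise [W], the condition in Theorem B says exactly that A(Γ) is coherent.

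**Theorem C.** *Let G act properly and cocompactly by isometries on the hyperbolic plane, and fix a finite symmetric generating set. For every rational subset R of G, the shortlex normal forms of the elements of R form a regular language, which can be computed from an automaton for R.*

*Hence G has decidable rational subset membership and submonoid membership, and its rational subsets are effectively closed under intersection and complement.*

Theorem C is the surface analogue of Benois' theorem for free groups [B]. It applies to all closed hyperbolic surface groups and all reflection groups of compact hyperbolic Coxeter polygons, including the pentagon group. We do not claim a classification of all Coxeter groups.

The three proofs are independent. Theorem B is obtained by combining Kazachkov's theorem and Theorem 0 with known embedding and combination theorems. The main new idea of the paper is the planar pumping argument in Lemma 4.1.

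### Conventions

An *automaton over G* is a finite directed graph with edges labelled by elements of G. Its vertices are called *states*. Paths are directed, and the label of a path is the product of its edge labels. A *rational subset* is the set of labels of paths from a given state to a given set of states.

Rational subsets are effectively closed under products and inverses. So if rational subset membership is decidable, we can decide whether rational subsets R and R′ intersect, by testing 1 ∈ R⁻¹R′.

## 2. Proof of Theorem A

Suppose G has decidable rational subset membership, and let X = (x₁, …, x_k) with k ≥ 1. We can test whether 1 ∈ Sgp(X). The semigroup is a group exactly when it contains every xᵢ⁻¹. By cancellation, X fails to be a free basis exactly when 1 ∈ Sgp(X), or xᵢX\* meets xⱼX\* for some i ≠ j. So all three problems are decidable.

By Theorem 0 and the cited results for F₂ × F₂, it remains to prove the last assertion of Theorem A for

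P = A(P₄) = ⟨a, b, c, d | [a,b], [b,c], [c,d]⟩.

The group P contains the right-angled Artin group of the bi-infinite path ([DLS]; see [GN, Lemma 3.5]). It therefore contains P ∗ P ∗ F for every finitely generated free group F, and we may work in such a free product.

### 2.1. From automata to semigroups

We use the encoding of states from [LS]. Take an automaton over a group K with state set Q. To an edge e from p to q with label g, assign the element x_e = p g q⁻¹ of K ∗ F(Q).

**Lemma 2.1.**

1. *The semigroup generated by the x_e contains 1 if and only if some nonempty closed path has label 1.*
2. *Suppose no nonempty path has label 1. Then the x_e freely generate a semigroup if and only if every path is determined by its endpoints and label.*

*Proof.* A nonempty sequence of edges splits uniquely into maximal consecutive paths. The corresponding product is

(p₁g₁q₁⁻¹)(p₂g₂q₂⁻¹) ⋯ (p_k g_k q_k⁻¹), with qᵢ ≠ pᵢ₊₁,

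where the i-th path runs from pᵢ to qᵢ and has label gᵢ.

Suppose no i has both gᵢ = 1 and pᵢ = qᵢ. After deleting the trivial gᵢ, no letter of Q is adjacent to its inverse, so the product is nontrivial by the normal form theorem. Conversely, a closed path with label 1 gives the product 1. This proves (1).

In (2), all gᵢ are nontrivial, so the product determines, and is determined by, the sequence of triples (pᵢ, gᵢ, qᵢ). ∎

### 2.2. A computation in P

There are positive integers h and αⱼ, βⱼ, γⱼ, δⱼ (1 ≤ j ≤ r) with the following properties. The progressions αⱼ + βⱼℕ are pairwise disjoint, and for the partial function

f(αⱼ + βⱼk) = γⱼ + δⱼk (k ≥ 0),

the set W = {n ≥ 1 : fᵏ(n) = h for some k ≥ 0} is not recursive. This is the standard arithmetic form of Minsky's theorem on two-counter machines [Min]. One encodes a configuration (s, x, y) of a machine with M states by s + M·2ˣ3ʸ; see [K, §3].

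The next construction is a version of the simulation of Aalbersberg and Hoogeboom [AH], also used in [LS]. Define two automata over P.

- 𝒰 has states p, p₁, …, p_r. For each j it has an edge p → pⱼ labelled a b^{αⱼ} c^{γⱼ}, a loop at pⱼ labelled b^{βⱼ} c^{δⱼ}, and an edge pⱼ → p labelled d.
- 𝒱 has states q, q′. It has an edge q → q′ labelled ad, a loop at q′ labelled bc, and an edge q′ → q labelled bc.

Every edge label has positive total exponent sum. Let U and V be the sets of labels of closed paths at p and q respectively.

**Lemma 2.2.** *The sets Ubʰ and bⁿV intersect if and only if n ∈ W. In each of 𝒰 and 𝒱, a path is determined by its endpoints and label.*

*Proof.* The elements of U and V are the products

u = ∏_{t=1}^{k} a b^{n_t} c^{f(n_t)} d and v = ∏_{t=1}^{l} a d (bc)^{m_t},

with k, l ≥ 0, n_t in the domain of f, and m_t ≥ 1. Put n_{k+1} = h.

Suppose ubʰ = bⁿv. Retracting onto the free group ⟨b,d⟩ gives k = l, n₁ = n and m_t = n_{t+1}. Retracting onto the free group ⟨a,c⟩ gives m_t = f(n_t). Thus fᵏ(n) = h. The converse follows by repeated use of the identity

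bˣ · ad(bc)ʸ = a bˣ cʸ d · bʸ.

The image of u in ⟨b,d⟩ determines the n_t. These determine the closed path, since the progressions are disjoint. Likewise v determines its closed path. Both automata are strongly connected, so the case of arbitrary endpoints follows by attaching fixed paths at both ends. ∎

### 2.3. The identity and group problems

Let 𝒱⁻¹ be 𝒱 with edges reversed and labels inverted. Form ℛ from 𝒰 and 𝒱⁻¹ by adding an edge p → q labelled bʰ. This automaton has two properties.

- The labels of paths from p to q form the set R = UbʰV⁻¹, and bⁿ ∈ R if and only if n ∈ W.
- Every nonempty closed path lies in 𝒰 or in 𝒱⁻¹, so its label has nonzero exponent sum.

Take two copies of ℛ, over the two factors of P ∗ P, and mark the second copy with bars. Add an edge q → p̄ labelled b⁻ⁿ b̄⁻ⁿ and an edge q̄ → p labelled 1.

A nonempty closed path with label 1 must use the new edges. After a cyclic rotation, its label is

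∏_{i=1}^{k} (rᵢ b⁻ⁿ)(b̄⁻ⁿ s̄ᵢ), with k ≥ 1 and rᵢ, sᵢ ∈ R.

The brackets alternate between the two free factors. If the product is trivial, some bracket is trivial, so bⁿ ∈ R. Conversely, if bⁿ ∈ R, there is such a path with k = 1.

Only one edge label depends on n. Lemma 2.1(1) therefore gives a fixed finite set X with 1 ∉ Sgp(X), and computable elements yₙ, such that

1 ∈ Sgp(X ∪ {yₙ}) if and only if n ∈ W.

This proves the assertion for the identity problem.

If a nonempty product equals 1, cyclically permuting it shows that its factors generate a group as a semigroup. Hence n ∈ W if and only if Sgp(Y ∪ {yₙ}) is a group for some Y ⊆ X. There are finitely many Y, so for at least one of them the group problem for Y ∪ {yₙ} is undecidable.

### 2.4. The freeness problem

Take the disjoint union of 𝒰 and 𝒱. Add states ι and φ, and four edges:

- ι → p labelled a, and ι → q labelled abⁿ;
- p → φ labelled bʰd, and q → φ labelled d.

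Every nonempty path has a label of positive exponent sum. By Lemma 2.2, two distinct paths with the same endpoints and label must run from ι to φ, one through 𝒰 and one through 𝒱. Such paths exist exactly when n ∈ W. Again only one label depends on n, so Lemma 2.1(2) completes the proof of Theorem A. ∎

## 3. Proof of Theorem B

Induced subgraphs of Γ define subgroups of A(Γ) [vdL].

### 3.1. Undecidability

We use a theorem of Jankiewicz and Schreve [JS]. Suppose an Artin group is two-dimensional (it has no spherical triangle), or is irreducible spherical of a type other than E₆, E₇, E₈. For each irreducible spherical set T of generators, let z_T generate the centre of the corresponding subgroup. Then suitable powers of the z_T are the standard generators of a right-angled Artin subgroup. In its graph, distinct T and T′ are adjacent exactly when they are nested, or are disjoint and completely joined by edges labelled 2.

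Let Δ be of type (b) or (d). Then A(Δ) is two-dimensional or of spherical type A₃, B₃ or H₃, so the theorem applies. Keep only those T that are single vertices or edges with label greater than 2. The induced graph on these T is Δ with each edge of label greater than 2 subdivided once. It is a cycle of length at least 4.

Type (a) gives F₂ × F₂ = A(C₄) by Theorem 0. So in all three cases A(Γ) contains some A(Cₙ) with n ≥ 4. This group has a fixed finitely generated subgroup with undecidable membership problem, by [Mih] for n = 4 and by [K] for n ≥ 5.

### 3.2. Decidability

Suppose Γ has no induced subgraph of type (a), (b) or (d).

A clique has at most one edge with label greater than 2. Indeed, two such edges sharing a vertex give type (b). Once that is excluded, two disjoint such edges give type (a). By Theorem 0, the Artin group of each clique has decidable rational subset membership.

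Let e be an edge with label greater than 2. Any common neighbour of its endpoints is joined to both by edges labelled 2. Any two common neighbours are adjacent, since type (a) is excluded. Thus e lies in a unique maximal clique.

Since Γ is chordal, its maximal cliques can be arranged in a tree so that those containing any given vertex form a subtree [Ga]. Comparing presentations shows that A(Γ) is the fundamental group of the corresponding tree of groups. The vertex groups are the A(K), and the edge groups are the A(K ∩ K′). By the preceding paragraph, the edge groups are finitely generated free abelian.

Kapovich, Weidmann and Myasnikov [KWM, Theorem 5.13] prove that the fundamental group of a finite graph of finitely generated groups has decidable subgroup membership under the following hypotheses. Here E is any edge group in an incident vertex group H.

1. Vertex and edge groups have decidable subgroup membership, and all subgroups of edge groups are finitely generated.
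2. Given a finite X ⊆ H and g ∈ H, one can decide whether ⟨X⟩ meets gE, and find a common element if it does.
3. Given a finite X ⊆ H, one can compute generators of ⟨X⟩ ∩ E.

Condition 1 holds here. Condition 2 is an intersection problem for rational subsets of H, and a common element can be found by enumeration.

For condition 3, enumerate the elements of ⟨X⟩ ∩ E, and let N be the subgroup generated by those found so far. In a computable basis of E we have N = ⊕ dᵢℤ with dᵢ ≥ 0. Hence

E ∖ N = ⋃ᵢ {x ∈ E : xᵢ ∉ dᵢℤ}

is effectively rational. So we can test whether ⟨X⟩ meets E ∖ N. We stop when it does not, which eventually happens because ⟨X⟩ ∩ E is finitely generated. This proves Theorem B. ∎

## 4. Proof of Theorem C

We show that whenever an automaton can move between two points of the hyperbolic plane ℍ, it can do so near the geodesic joining them. The algorithm then follows.

### 4.1. Set-up

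Fix o ∈ ℍ and an automaton over G with state set Q. Its *cover* is the directed graph on G × Q with an edge (g,p) → (gs,q) for each g ∈ G and each edge p → q labelled s. From now on, *vertex* means a vertex of the cover.

Write u ≼ v if there is a path, possibly empty, from u to v. This preorder is invariant under the left action of G. Put F(u) = {v : u ≼ v}.

Draw the vertex (g,q) at the point go, and draw edges as geodesic segments. Distances between vertices are measured in ℍ. Every bounded set contains finitely many vertices. Let L bound the lengths of the edges.

A path is drawn as a curve. At each time, its *current vertex* is the last vertex it has passed. The current vertex is within L of the moving point, and it is nondecreasing for ≼.

Let Λ(u) be the set of ξ ∈ ∂ℍ such that some sequence in F(u) converges to ξ while staying within bounded distance of a geodesic ray. Then Λ(gu) = gΛ(u), and u ≼ v implies Λ(v) ⊆ Λ(u).

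### 4.2. Pumping along an axis

**Lemma 4.1.** *Identify ℍ with the upper half-plane, and suppose c ∈ G acts as z ↦ λz with λ > 1. Let ℓ be the imaginary axis. For each n, let γₙ be a path starting at a vertex xₙ and passing through points αₙ, βₙ, ωₙ in this order. Let σₙ be its part from βₙ to ωₙ. Assume that:*

- *αₙ, βₙ ∈ ℓ, with αₙ → ∞ and βₙ → 0, and ωₙ → 1;*
- *σₙ lies in {Re z ≥ 0}, and εₙ := max{Im z : z ∈ σₙ} tends to 0.*

*Then (0,∞) ⊆ Λ(xₙ) for infinitely many n.*

*Proof.* **Step 1: long jumps along ℓ.** Let vₙ and wₙ be the current vertices at αₙ and βₙ, so that xₙ ≼ vₙ ≼ wₙ. The vertices within L of ℓ form finitely many ⟨c⟩-orbits. After passing to a subsequence, there are fixed vertices v and w with

vₙ = c^{aₙ}v, wₙ = c^{−bₙ}w, and aₙ, bₙ → +∞.

We may assume that sₙ = aₙ + bₙ is strictly increasing. Then

v ≼ c^{−s_t}w for every t. (1)

The interval (0,∞) is c-invariant and xₙ ≼ c^{aₙ}v. So it suffices to prove that (0,∞) ⊆ Λ(v).

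For r > 0, let ρ(r) = {z ∈ ℍ : |z| = r, Re z ≥ 0}. This is a geodesic ray ending at r. Suppose some ξ > 0 is not in Λ(v). Then the set

E = {vertices of F(v) within L of ρ(ξ)}

is finite.

The curve τₙ = c^{bₙ}σₙ lies in {Re z ≥ 0}. It starts with current vertex w, and it ends at a point of modulus Rₙ = λ^{bₙ}|ωₙ|, which tends to infinity. Discarding finitely many terms and reindexing, we may assume that every τₙ starts in {|z| < λ^{s₁}ξ}.

For λ^{s₁}ξ ≤ r ≤ Rₙ, the curve τₙ meets ρ(r). Let zₙ(r) be the first meeting point and yₙ(r) the current vertex there. Then

w ≼ yₙ(r) ≼ yₙ(r′) whenever r ≤ r′. (2)

**Step 2: a repetition of bounded period.** Put N = |E| + 1 and K = s_N − s₁. These numbers do not depend on n. Take n so large that λ^{−K}Rₙ ≥ λ^{s_N}ξ.

For 1 ≤ j ≤ N, put uⱼ = yₙ(λ^{sⱼ}ξ). By (1) and (2), c^{−sⱼ}uⱼ lies in F(v). It is also within L of ρ(ξ), so it lies in E. Two of these N vertices coincide. Hence uⱼ = cᵏuᵢ for some i < j, where k = sⱼ − sᵢ satisfies 1 ≤ k ≤ K.

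Put u = uᵢ. Then u ≼ cᵏu, so w ≼ u ≼ c^{mk}u for all m ≥ 0. Together with (1), this gives

c^{mk−s_t}F(u) ⊆ F(v) for all m ≥ 0 and all t. (3)

**Step 3: moving the end of τₙ onto ρ(ξ).** Choose t with λ^{s_t}ξ ≥ Rₙ. Let m ≥ 0 be least such that r := λ^{s_t−mk}ξ is at most Rₙ. Then

r ≥ λ^{−K}Rₙ ≥ λ^{s_N}ξ.

By (2), yₙ(r) ∈ F(u). By (3), the vertex c^{mk−s_t}yₙ(r) lies in F(v). It is within L of the point

ζₙ = c^{mk−s_t}zₙ(r) ∈ ρ(ξ),

so it lies in E. On the other hand,

Im ζₙ / ξ = Im zₙ(r) / r ≤ λ^{bₙ}εₙ / (λ^{−K}Rₙ) = λᴷεₙ / |ωₙ| → 0.

Thus the points ζₙ leave every bounded subset of ℍ while staying within L of the finite set E. This is a contradiction. ∎

### 4.3. A dichotomy

**Proposition 4.2.** *If the automaton is strongly connected, there is a constant D for which one of the following holds.*

1. *For every path γ from x to y, the segment [x,y] lies in the D-neighbourhood of γ.*
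2. *The relation ≼ is symmetric, and for every vertex u, every point of ℍ is within D of F(u).*

Step 3 below is related to the theorem of Jacques and Short [JSh] that recognises groups among semigroups of isometries by their limit sets. We give a direct argument.

*Proof.* Suppose (1) fails for every D.

**Step 1: paths crossing a fixed sector.** There are paths γₙ from xₙ to yₙ, and points zₙ ∈ [xₙ,yₙ], with d(zₙ,γₙ) → ∞. By cocompactness we may translate so that the zₙ are bounded. Then d(o,γₙ) → ∞.

Use the disc model centred at o. After passing to a subsequence, xₙ and yₙ converge to boundary points. These are distinct, because the segments [xₙ,yₙ] meet a bounded set.

Choose a continuous polar angle along γₙ. After a further subsequence, and a reflection of the model if necessary, its initial value tends to some θ₀, and its final value exceeds its initial value by at least a fixed θ ∈ (0,π). Let J be the boundary arc with angles in [θ₀ + θ/4, θ₀ + θ/2], and call its endpoints η and ω, in this order. For large n, a subcurve γₙ′ of γₙ stays in the closed sector over J and runs from the radius [o,η) to a point ωₙ on the radius [o,ω).

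**Step 2: Λ(u) = ∂ℍ for every u.** Endpoint pairs of axes of hyperbolic elements of G are dense in ∂ℍ × ∂ℍ. Choose orientation-preserving hyperbolic elements c₁, c₂ whose axes cut off disjoint closed arcs J₁, J₂ in the interior of J.

Let ℓ be the axis of c₁. Name its endpoints α and β so that η, α, β, ω occur in this order along J. Outside a large ball about o, the line ℓ cuts the sector into three pieces, adjacent to the arcs [η,α], [α,β] and [β,ω]. For large n, the curve γₙ′ avoids this ball, starts in the first piece and ends in the third.

Let αₙ and βₙ be its first and last meeting points with ℓ. Then αₙ → α, βₙ → β and ωₙ → ω. After βₙ, the curve stays in the closure of the third piece. These final subcurves accumulate only on [β,ω], since d(o,γₙ) → ∞.

Identify ℍ isometrically with the upper half-plane so that α, β, ω become ∞, 0, 1. The hypotheses of Lemma 4.1 now hold with c = c₁ or c₁⁻¹, and (0,∞) corresponds to ∂ℍ ∖ J₁. So Λ(xₙ) ⊇ ∂ℍ ∖ J₁ along a subsequence.

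Apply the same argument to c₂ along that subsequence. Since J₁ and J₂ are disjoint, some xₙ has Λ(xₙ) = ∂ℍ. By strong connectivity, every vertex u has a path to a translate of this xₙ. Hence Λ(u) = ∂ℍ.

**Step 3: density and symmetry.** Fix a state q. For y ∈ F((1,q)), the function

z ↦ d(z,y) − d(z,o)

extends continuously to ℍ ∪ ∂ℍ. Its value at ξ ∈ ∂ℍ is the Busemann function of ξ evaluated at y. This value tends to −∞ when y converges to ξ within bounded distance of a ray.

By Step 2, the open sets on which these functions are less than −1 cover ∂ℍ. They therefore cover the complement of a ball about o. Since Q is finite, G-invariance gives a constant D such that

d(u,z) > D implies d(u′,z) < d(u,z) − 1 for some u′ ∈ F(u).

Iterating, we find that every point of ℍ is within D of every F(u).

Let B be the finite set of vertices within D of o, and choose b ∈ B maximal for the preorder. If b ≼ u, then u ≼ b′ for some b′ ∈ B, and maximality gives b′ ≼ b. Thus all vertices of F(b) are mutually reachable. By strong connectivity, every vertex is a translate of a vertex of F(b). Hence ≼ is symmetric, and (2) holds. ∎

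### 4.4. Paths near geodesics

**Proposition 4.3.** *For every automaton over G there is a constant C such that, whenever x ≼ y, some path from x to y lies in the C-neighbourhood of [x,y].*

*Proof.* Let geodesic triangles in ℍ be δ-slim. We first find D₁ with the following property:

(∗) If u ≼ v and z ∈ [u,v], there is a vertex m with u ≼ m ≼ v and d(m,z) ≤ D₁.

For a strongly connected automaton, either alternative of Proposition 4.2 gives (∗).

In general, a path from u to v splits into at most |Q| subpaths lying over strongly connected components, joined by at most |Q| − 1 single edges. By slimness of geodesic polygons, z is within 2|Q|δ of the segment joining the endpoints of one of these pieces. If that piece is a single edge, take m to be its initial vertex. Otherwise apply the strongly connected case to its component. This proves (∗).

Now let x ≼ y. Put Z = [x,y], D₂ = D₁ + 2δ and r = 2D₂ + 4δ + 2. Suppose u ≼ v are both within D₂ of Z, and d(u,v) > r. Let z be the midpoint of [u,v], and let u′, v′ be the points of Z nearest to u, v.

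The point z is more than 2δ from [u,u′] and from [v,v′]. By slimness of quadrilaterals, it is within 2δ of Z. The vertex m given by (∗) is therefore within D₂ of Z, and

max(d(u,m), d(m,v)) ≤ d(u,v)/2 + D₁ ≤ d(u,v) − 1.

By induction we obtain a chain x = u₀ ≼ u₁ ≼ ⋯ ≼ u_k = y of vertices within D₂ of Z, with d(uᵢ,uᵢ₊₁) ≤ r.

There are only finitely many G-orbits of pairs u ≼ v with d(u,v) ≤ r. Choose a connecting path for a representative of each orbit. Translates of these finitely many paths join up the chain and stay uniformly close to Z. ∎

### 4.5. The algorithm

We have not computed C, and the algorithm will not need it.

Let Σ be the given generating set. Since G is hyperbolic, its shortlex normal forms give an automatic structure [E]. In particular, the normal forms are geodesic, form a regular language and can be computed. Moreover, given an automaton for the normal forms of a set X ⊆ G, and s ∈ Σ, we can compute one for the normal forms of Xs.

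Subdivide the edges of the input automaton so that all labels lie in Σ ∪ {1}. Let q₀ be its initial state, and put

X_q = {g ∈ G : (1,q₀) ≼ (g,q)}.

It suffices to compute an automaton for the normal forms of each X_q.

**Regular approximations.** Let B_k be the ball of radius k in the word metric. For a word w = w₁⋯wₙ, consider triples (i,h,p) with 0 ≤ i ≤ n, h ∈ B_k and p ∈ Q. Such a triple represents the vertex (w₁⋯wᵢh, p). Allow the following moves, provided the middle coordinates lie in B_k:

- (i,h,p) → (i,hs,p′), for an edge p → p′ labelled s;
- (i,h,p) ↔ (i+1, wᵢ₊₁⁻¹h, p).

The first move follows an edge of the cover. The second does not change the represented vertex.

Let W_q(k) be the set of words w for which (n,1,q) can be reached from (0,1,q₀). This language is effectively regular, by the usual argument for two-way automata [V]. Explicitly, w ∉ W_q(k) exactly when there are sets S₀, …, Sₙ ⊆ B_k × Q that are jointly closed under the moves, with (1,q₀) ∈ S₀ and (1,q) ∉ Sₙ. A finite automaton can guess these sets and check them while reading w.

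Let X_q(k) be the set of elements whose normal form lies in W_q(k). Then X_q(k) ⊆ X_q, and 1 ∈ X_{q₀}(k).

**The approximations are eventually exact.** The orbit map G → ℍ is a quasi-isometry. Proposition 4.3 and the stability of quasigeodesics therefore give an integer k₀ with the following property. If w is the normal form of g ∈ X_q, then some path from (1,q₀) to (g,q) has every G-coordinate within word distance k₀ of a prefix of w.

Choose such a prefix for each vertex of the path, taking the empty prefix at the start and w at the end. Since w is geodesic, consecutive choices differ in length by at most 2k₀ + 1. The moves can therefore simulate the path when k ≥ 3k₀ + 2. For these k, we have X_q(k) = X_q for every q.

**Recognising exactness.** For k = 1, 2, …, test whether

X_p(k)s ⊆ X_q(k) for every edge p → q labelled s. (4)

These are inclusions between computable regular languages of normal forms, so the test is effective. It succeeds for large k, because the sets X_q satisfy (4). Whenever it succeeds, induction on path length gives X_q ⊆ X_q(k), and hence equality.

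We have thus computed an automaton for the normal forms of any rational subset. This decides membership. Intersections and complements are obtained by the same operations within the regular language of normal forms. Theorem C follows. ∎
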